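\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\title{Maximal Seshadri constants of very ample divisors\\ on algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a very ample divisor of degree $l=L^2$ on a normal projective
surface, in any characteristic. We prove that the $n$ point Seshadri constant
of $L$ has the largest possible value $\sqrt{l/n}$ whenever
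$\sqrt n\ge\sqrt l+5$. The best threshold previously known for all surfaces was
$n\ge 4l$. The new threshold $l+O(\sqrt l)$ is optimal in its leading term and
in the order of its error term: rational scrolls show that $5$ cannot be
replaced by any number less than $1$.
\end{abstract}

\section{Introduction}

This paper computes multipoint Seshadri constants of very ample divisors on
arbitrary surfaces. We show that once the number of points is slightly larger
than the degree of the surface, these two numbers determine the constant.

By a surface we mean an integral normal projective variety $X$ of dimension
$2$ over an algebraically closed field $\kk$ of any characteristic. Let $L$ be
an ample Cartier divisor on $X$ and put $l=L^2$. Given distinct smooth points
$p_1,\dots,p_n$, let $Y\to X$ be their blow up, let $E$ be the sum of the
exceptional curves and let $L'$ be the pullback of $L$. The Seshadri constant
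$\epsilon(L,p_1,\dots,p_n)$ is the largest $c$ for which $L'-cE$ is nef. We
write $\epsilon(L,n)$ for the supremum of the numbers $c$ such that
$\epsilon(L,p_1,\dots,p_n)\ge c$ on a nonempty open subset of $X^n$. If $\kk$
is uncountable, this is the Seshadri constant at $n$ very general points. Nef
classes have nonnegative square, so $\epsilon(L,n)\le\sqrt{l/n}$. When equality
holds, the constant is called \emph{maximal}.

For very ample $L$, Harbourne \cite[Theorem I.1]{H} proved that
$\epsilon(L,n)\ge\varepsilon_{n,l}$, where
\[
\varepsilon_{n,l}=\max\Bigl\{\min\Bigl(\frac{r}{nd},\frac{dl}{r}\Bigr)\;\Big|\;
r,d\in\mathbf Z,\ 1\le r\le n,\ 1\le d\Bigr\}.
\]
For $n\le l$ this bound is $1$, which is the true value on a scroll. For $n>l$
it gives maximality exactly when $nl$ is a square.

Much more has become known in 2026. OpenAI proved Nagata's conjecture \cite{N}
for the complex plane \cite{O1}, and proved that on every smooth complex
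polarized surface $\epsilon(L,n)$ is maximal for all large $n$ \cite{O2}. For
very ample $L$ with $l\ge2$, maximality for $n\ge4l$ is due to Bruce
\cite[Theorem B]{Br} for smooth surfaces in characteristic $0$; see also Laface
and Ugaglia \cite[Theorem 1]{LU}. Ito \cite{I3} obtains the same threshold for
possibly singular surfaces in every characteristic. The threshold drops to
$n\ge l$ if $|L|$ contains an integral curve with a node at a smooth point of
$X$ (\cite[Theorem A]{Br}, \cite[Theorem 7.2]{I3}). However, no such curve
exists on a scroll or a cone, since a tangent hyperplane contains the ruling
through its point of tangency. Our main result needs no hypothesis of this
kind. It is proved in Section~\ref{sec:sum}.

\begin{theorem}\label{main}
Let $L$ be a very ample divisor on a surface $X$, or more generally an ample
Cartier divisor such that $|L|$ contains an integral curve. Put $l=L^2$. Then
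\[
\epsilon(L,n)=\sqrt{l/n}\qquad\text{for all } n\ge(\sqrt l+5)^2 .
\]
\end{theorem}

The constant $5$ can usually be lowered. By the next result it can be taken to
be $2$ when $l$ is a square, and $3+o(1)$ for arbitrary $l\to\infty$.

\begin{proposition}\label{refined}
With $X$, $L$ and $l$ as in Theorem~\ref{main}, $\epsilon(L,n)$ is maximal in
each of the following cases:
\begin{itemize}
\item[(a)] $n\ge(1+2/r)^2l$, where $r$ is a positive integer dividing $2l$ and
$r^2\le l$;
\item[(b)] $n\ge(1+1/a)^2l$, where $a$ is a positive integer with
$9a^2+7a+4\le l$.
\end{itemize}
\end{proposition}

Taking $r=l=1$ in (a) recovers maximality for $n\ge9$ points of $\PP^2$, and
taking $r=2$ recovers the threshold $4l$ for $l\ge4$. The next proposition shows
that little room is left. Let $n_0(l)$ be the least integer such that
$\epsilon(L,n)$ is maximal for all $n\ge n_0(l)$ and every very ample $L$ of
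degree $l$ on every surface over $\kk$.

\begin{proposition}\label{sharp}
Let $l\ge2$.
\begin{itemize}
\item[(a)] If $L$ is the hyperplane class of a smooth rational normal scroll of
degree $l$, and $n=l+2i+1$ for an integer $0\le i<\sqrt l$, then
$\epsilon(L,n)=\varepsilon_{n,l}=(l+i)/n<\sqrt{l/n}$.
\item[(b)] We have $l+2\sqrt l\le n_0(l)<l+10\sqrt l+26$. Moreover,
$n_0(l)\le l+(6+o(1))\sqrt l$ as $l\to\infty$.
\end{itemize}
\end{proposition}

For example, in degree $l=100$ maximality on all surfaces was known for
$n\ge400$. We obtain it for $n\ge144$, and it is false for $n=119$.

In particular, the best possible lower bound for $\epsilon(L,n)$ in terms of
$n$ and $l$ is now known for all but $O(\sqrt l)$ values of $n$ in each degree.
We have not determined it for all of the remaining values, nor have we found
the exact value of $n_0(l)$.

We record two corollaries. The Nagata--Biran--Szemberg conjecture
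\cite[Conjecture 2.1]{SS} predicts, for an ample divisor $H$ on a smooth complex
surface, that $\epsilon(H,n)$ is maximal for $n\ge\nu^2H^2$ whenever $|\nu H|$
contains a smooth curve of positive genus. The first corollary does not reach
this threshold, but it differs from it only by a term of lower order, and it
assumes nothing about the genus or the singularities of the curve.

\begin{corollary}\label{corA}
Let $H$ be an ample Cartier divisor on a surface, and suppose that $|\nu H|$
contains an integral curve. Then $\epsilon(H,n)=\sqrt{H^2/n}$ for all
$n\ge\nu^2H^2+10\nu\sqrt{H^2}+25$.
\end{corollary}

\begin{corollary}\label{corB}
Let $X$, $L$, $l$ and $n$ be as in Theorem~\ref{main}, and fix positive integers
$d$ and $m$. On the blow up of $n$ general points, $dL'-mE$ is ample if and only
if $d^2l>m^2n$, and $|dL'-mE|$ is empty if $d^2l<m^2n$.
\end{corollary}

We follow the general strategy of \cite{O2}, as explained in \cite{I3,LU}. One
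degenerates sections to monomials (see \cite{I1}), obtains a one parameter
family of quadrilaterals from valuations along a curve with two branches (an
idea going back to \cite{CFKLRS}), and compresses a suitable quadrilateral to a
triangle. As in \cite{DHKRS,T}, we replace the $n$ points by a single valuation.

The first degeneration turns $X$ into the cone over a rational normal curve of
degree $l$. On this cone, an integral curve with a node at a smooth point has
degree at least $2l$, which accounts for the threshold $4l$. Two new ingredients
remove the factor $4$. In Section~\ref{sec:germs} we use a curve of degree only
$l+2l/r$, whose two branches meet at the \emph{vertex} of the cone. This needs a
divisibility condition on $l$, and it yields Proposition~\ref{refined}(a) in
Section~\ref{sec:sesh}. In Section~\ref{sec:sum} we show that the estimate we
need is additive in $l$, which removes the divisibility condition. The
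corollaries are proved in Section~\ref{sec:appl}.

\section{Vanishing Orders along Germs}\label{sec:germs}

Let $K$ be an extension field of $\kk$. A \emph{germ} over $K$ is a pair
$\Gamma=(x_0,\gamma)$ with $x_0\in K^*$ and $\gamma\in K[[x-x_0]]$; we think of
it as the formal curve $y=\gamma(x)$. Fix a real number $t\ge1$. For
$0\ne f\in K[x^{\pm1},y]$, write $f=\sum c_{ij}(x-x_0)^i(y-\gamma)^j$ and put
\[
v_{\Gamma,t}(f)=\min\{\,i+tj \mid c_{ij}\ne0\,\}.
\]
We say that a finite dimensional subspace $V\subset\kk[x^{\pm1},y]$
\emph{reaches} the real number $w$ if, for every germ $\Gamma$ over every $K$,
some nonzero $f\in V\otimes K$ has $v_{\Gamma,t}(f)\ge w$.

The inequality $v_{\Gamma,t}(f)\ge w$ is a finite system of linear equations in
$f$. The entries of its matrix are polynomials over $\kk$ in $x_0^{\pm1}$ and
the coefficients of $\gamma$. So $V$ reaches $w$ if and only if all minors of
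size $\dim V$ of this matrix vanish identically. In particular, it is enough to
test the \emph{generic} germ, for which $x_0$ and the coefficients of $\gamma$
are algebraically independent over $\kk$.

Given a real number $s>0$, order the monomials $x^iy^j$ by their weight $i+sj$,
breaking ties by $j$. Let $\ini_s(V)$ be the span of the least monomials of the
nonzero elements of $V$.

\begin{lemma}\label{moves}
If $V$ reaches $w$, then so does each of the following:
\begin{itemize}
\item[(a)] any finite dimensional space containing $V$;
\item[(b)] the image of $V$ under a substitution $x\mapsto cx$,
$y\mapsto c'x^my+\phi(x)$, where $c,c'\in\kk^*$, $m\in\mathbf Z$ and
$\phi\in\kk[x^{\pm1}]$;
\item[(c)] the space $\ini_s(V)$;
\item[(d)] the span of the monomials $x^iy^j$ with $i\in I$ and
$0\le j\le b_i-a_i$, in case $V$ is spanned by those with $i\in I$ and
$a_i\le j\le b_i$, for integers $0\le a_i\le b_i$.
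\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear. A substitution as in (b) permutes the germs, and it matches
their coordinates $x-x_0$ and $y-\gamma$ up to units of $K[[x-x_0]]$. This
gives (b).

For (c), choose a basis $f_1,\dots,f_N$ of $V$ with distinct least monomials.
Choose positive integers $a,b$ with $b/a$ slightly larger than $s$, so that the
least monomial of each $f_\nu$ is the only one minimizing $ai+bj$. After
division by a power of $\tau$, each $f_\nu(\tau^ax,\tau^by)$ is a polynomial in
$\tau$ whose value at $\tau=0$ is the least term of $f_\nu$. The minors for this
basis are polynomials in $\tau$. By (b) they vanish for all $\tau\in\kk^*$, so
they vanish for $\tau=0$.

For (d), substitute $y+1$ for $y$. The result is the direct sum over $i\in I$ of
the spaces $\{x^i(1+y)^{a_i}g(y)\mid\deg g\le b_i-a_i\}$. Now apply (c).
\end{proof}

For a positive integer $l$ and a real number $d\ge0$, let
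$W_l(d)\subset\kk[x,y]$ be the span of the monomials $x^\alpha y^\beta$ with
$\alpha+l\beta\le d$. For an integer $k\ge0$, the space $W_l(lk)$ consists of
the sections of $\mathcal O(k)$ on the cone over the rational normal curve of
degree $l$. We call a real number $\lambda\ge1$ \emph{admissible for $l$} if,
with
\[
t=\lambda^2l,
\]
no space $W_l(d)$ reaches a number $w>\lambda d$. To prove admissibility, we
will use Lemma~\ref{moves} to pass to a triangle of the following kind.

\begin{lemma}\label{triangle}
Let $T\subset\mathbf R^2$ be a triangle of area $l/2$ whose projection to the
first axis has length $\lambda l$. Let $t=\lambda^2l$, let $k\ge0$ be real, and
let $\Gamma$ be the germ with $x_0=1$ and $\gamma=1$. If the exponents of
$0\ne f\in\kk[x^{\pm1},y]$ lie in a translate of $kT$, then
$v_{\Gamma,t}(f)\le\lambda lk$.
\end{lemma}

\begin{proof}
Write $f=\sum x^if_i(y)$, and let $j$ be the least order of vanishing at $y=1$
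of a nonzero $f_i$. The largest and smallest exponents of each nonzero $f_i$
differ by at least $j$. The longest vertical chord of $kT$ has length
$k/\lambda$. Hence $j\le k/\lambda$, and the vertical chords of length at least
$j$ lie over an interval of length $\lambda l(k-\lambda j)=\lambda lk-tj$. The
coefficient of $(y-1)^j$ in $f$ is therefore a nonzero Laurent polynomial in $x$
with exponents in an interval of this length. So it vanishes at $x=1$ to order
at most $\lambda lk-tj$.
\end{proof}

Now let $r$ be a positive integer with $r\mid2l$ and $r^2\le l$, and put
\[
q=\frac{2l}{r}-r,\qquad A=l+r+q=l\Bigl(1+\frac2r\Bigr),\qquad
h=\frac lA=\frac r{r+2},\qquad \mu=\frac{rq}{l}=2-\frac{r^2}{l}.
\]
Then $q$ is a positive integer and $1\le\mu<2$. We will use the coordinate
\[
u=y-x^{-r}-x^{l+q}.
\]
The curve $u=0$ passes through the vertex of the cone twice, at $x=0$ and at
$x=\infty$. The proof of the next lemma plays these two branches against each
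other.

\begin{lemma}\label{kite}
Let $0<b\le h$ and put $s=A/b-2r-2$. Let $Q$ be the convex hull of
\[
(0,0),\qquad(A-\mu b,0),\qquad(0,h),\qquad(-\mu b,b).
\]
Let $k\ge0$ be real and let $0\ne f\in W_l(lk)$. Expand $f$ in $x$ and $u$, and
let $x^iu^j$ be its least monomial for the weight $i+sj$. Then
\[
(\xi,j)\in kQ,\qquad\text{where}\quad\xi=i+rk-(2r+2)j.
\]
\end{lemma}

\begin{proof}
We have $A/b\ge A/h=l(r+2)^2/r^2\ge(r+2)^2$, so $s>0$ and $A/b>\mu$. The
polynomial $F=x^ru=x^ry-1-x^A$ is irreducible, being linear in $y$ with coprime
coefficients.

Suppose first that $F\nmid f$. Define $e$ by letting $e-rk$ be the minimum of
$\alpha-r\beta$ over the monomials $x^\alpha y^\beta$ of $f$, and put
\[
z=\frac er-\frac e{l+r},\qquad\text{so that}\qquad
e=(r+2-\mu)z\quad\text{and}\quad\frac{qe}{l+r}=\mu z .
\]
Since $\alpha+l\beta\le lk$, every monomial of $f$ satisfies
\begin{equation}\label{ydeg}
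\beta\le k-\frac e{l+r}.
\end{equation}
Since $\alpha\ge0$, those which attain the minimum also satisfy $\beta\ge k-e/r$.
The sum of the terms attaining the minimum is thus $x^{e-rk}g(x^ry)$, where $g$
is a nonzero polynomial whose exponents lie in an interval of length $z$. Hence
the order $\sigma$ of $g$ at $1$ is at most $z$.

If $x$ has weight $1$ and $u$ has weight $-r$, the part of $f$ of least weight
is $x^{e-rk}g(1+x^ru)$. It contains the monomial $x^{e-rk+r\sigma}u^\sigma$.
Therefore
\[
i-rj\ge e-rk\qquad\text{and}\qquad i+sj\le e-rk+(s+r)\sigma .
\]
Subtracting gives $j\le\sigma\le z$. The first inequality now yields
\begin{equation}\label{left}
\xi\ge e-(r+2)j\ge-\mu j .
\end{equation}
Put $\nu=\xi+(A/b)j=i+sj+rk$. The second inequality yields
\begin{equation}\label{branch0}
\nu\le e+(s+r)z=(A/b-\mu)z .
\end{equation}

The part of $f$ not involving $u$ is the Laurent polynomial
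$f(x,x^{-r}+x^{l+q})$, which is nonzero because $F\nmid f$. By \eqref{ydeg}, its
exponents are at most
\[
\max\bigl(\alpha+(l+q)\beta\bigr)\le lk+q\Bigl(k-\frac e{l+r}\Bigr)=(l+q)k-\mu z .
\]
So $i+sj\le(l+q)k-\mu z$, that is,
\begin{equation}\label{branchinf}
\nu\le Ak-\mu z .
\end{equation}
Adding $\mu$ times \eqref{branch0} to $A/b-\mu$ times \eqref{branchinf}
eliminates $z$ and gives
\[
\xi+(A/b)j\le(A-\mu b)k .
\]
Together with \eqref{left} and $j\ge0$, this puts $(\xi,j)$ in the triangle with
vertices $(0,0)$, $k(A-\mu b,0)$ and $k(-\mu b,b)$, which is contained in $kQ$.

In general, write $f=F^cf'$ with $F\nmid f'$. When $x$ and $y$ have weights $1$
and $l$, the degree of $F$ is $A$. Thus $f'\in W_l(lk')$, where $k'=k-c/h\ge0$.
Let $(\xi',j')\in k'Q$ be the point attached to $f'$ and $k'$. Since
$F^c=x^{rc}u^c$ and $r/h=r+2$, we have $j=j'+c$ and
\[
\xi=\xi'+rc+rc/h-(2r+2)c=\xi' .
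\]
Hence $(\xi,j)=(\xi',j')+(k-k')(0,h)$, which lies in $kQ$ by convexity.
\end{proof}

\begin{corollary}\label{basic}
If $r\mid2l$ and $r^2\le l$, then every real $\lambda\ge1+2/r$ is admissible
for~$l$.
\end{corollary}

\begin{proof}
Since $\lambda l\ge A$, we can write
\[
\lambda l=A+Mh-\mu b
\]
with an integer $M\ge1$ and with $0<\mu b\le h$. As $\mu\ge1$, we have $0<b\le h$.

Let $t=\lambda^2l$ and suppose that $W_l(lk)$ reaches $w$, where $k\ge0$ is
real. Rewrite this space in the coordinates $x,u$, take its initial space for
the weight $s$ of Lemma~\ref{kite}, and substitute $x^{-2r-2}y$ for $u$. By
Lemmas~\ref{moves} and~\ref{kite}, the span of the monomials with exponents in
$kQ-(rk,0)$ reaches $w$.

Because $b\le h$, the polygon $Q$ is the union of two triangles whose common
side is the vertical segment from $(0,0)$ to $(0,h)$. Sliding each vertical
chord of $Q$ down to the first axis therefore produces the triangle with
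vertices $(-\mu b,0)$, $(A-\mu b,0)$ and $(0,h)$. Apply Lemma~\ref{moves}(d), and
then substitute $x^{-M}y$ for $y$. We find that $w$ is reached by a space whose
exponents lie in a translate of $kT$, where $T$ has vertices
\[
(-\mu b,0),\qquad(A-\mu b,0),\qquad(-Mh,h).
\]
The area of $T$ is $Ah/2=l/2$. Since $Mh\ge\mu b$, its projection to the first
axis has length $A-\mu b+Mh=\lambda l$. Lemma~\ref{triangle} gives
$w\le\lambda lk$.
\end{proof}

\section{Seshadri Constants on Arbitrary Surfaces}\label{sec:sesh}

We now pass from the cone to $X$. The arguments involved are standard (compare
\cite{I1,I3,DHKRS}), and we give them in the form that we need.

\begin{proposition}\label{transfer}
Let $L$ be an ample Cartier divisor on a surface $X$ such that $|L|$ contains an
integral curve $B$, and let $n\ge l=L^2$. If $\sqrt{n/l}$ is admissible for $l$,
then $\epsilon(L,n)=\sqrt{l/n}$. More precisely, for each rational
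$0<c<\sqrt{l/n}$, the class $L'-cE$ is ample for all $n$-tuples in a nonempty
open subset of $X^n$.
\end{proposition}

\begin{proof}
Let $Y$ be the blow up at the geometric generic $n$-tuple. It is enough to show
that $D=L'-\sqrt{l/n}\,E$ is nef on $Y$. Indeed, $L'-cE$ is then a positive
combination of $D$ and $L'$ which has positive square and meets every curve
positively. So it is ample by Nakai's criterion, and ampleness is an open
condition.

Suppose that $D$ is not nef. On a resolution of $Y$ there is then a curve $C$
with $D\cdot C<0$. For a small rational $\delta>0$, the class $D-\delta C$ has
positive square and meets $L'$ positively. The same is true of
$L'-c'E-\delta C$ for a rational $c'$ slightly larger than $\sqrt{l/n}$. By
Riemann--Roch a multiple of this class is effective, and hence so is a multiple
of $L'-c'E$. Since $X$ is normal, we obtain positive integers $k,m$ with
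\[
m>k\sqrt{l/n}
\]
and a nonzero section of $kL$ with multiplicity at least $m$ at the $n$ generic
points. By semicontinuity, such a section exists for any $n$ distinct smooth
points of $X$ over any extension field of $\kk$.

We claim that $W_l(lk)$ has the same property for points of the affine plane.
Choose a point $o$ at which $B$ and $X$ are smooth, and local parameters $x,y$
at $o$ such that $y=0$ defines $B$. A local trivialization of $L$ embeds
$H^0(X,kL)$ in $\kk[[x,y]]$. If a nonzero section vanishes to order $\beta$
along $B$, then after removing $\beta B$ it restricts to a nonzero section of a
line bundle of degree $(k-\beta)l$ on $B$. The order $\alpha$ of this restriction
at $o$ thus satisfies $\alpha+l\beta\le lk$. Choose a basis $(f_\nu)$ of
$H^0(X,kL)$ for which the pairs $(\alpha_\nu,\beta_\nu)$ are distinct, and an
integer $N>lk$. After scaling $f_\nu$, we have
\[
\tau^{-\alpha_\nu-N\beta_\nu}f_\nu(\tau x,\tau^Ny)\equiv
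x^{\alpha_\nu}y^{\beta_\nu}\pmod\tau\qquad\text{in }\kk[x,y][[\tau]] .
\]
Distinct points $(x_i,y_i)\in K^2$, $1\le i\le n$, give distinct smooth
$K((\tau))$-points $(\tau x_i,\tau^Ny_i)$ of $X$. So some combination of the
series above, with coefficients in $K[[\tau]]$ not all divisible by $\tau$, has
multiplicity at least $m$ at each $(x_i,y_i)$. Its reduction modulo $\tau$ is a
nonzero element of $W_l(lk)\otimes K$ with the same property. This proves the
claim.

Now let $\Gamma=(x_0,\gamma)$ be any germ over $K$, and choose distinct
$c_1,\dots,c_n\in\kk$. Apply the claim to the $K((\tau))$-points of the curve
$y=\gamma(x)$ with $x=x_0+c_i\tau$. We get $f\in W_l(lk)\otimes K[[\tau]]$,
nonzero modulo $\tau$, with multiplicity at least $m$ at these points. Write
$f=\sum_jg_j\,(y-\gamma)^j$ with $g_j\in K[[\tau,x-x_0]]$. For $j<m$, the series
$g_j$ is divisible by $\prod_i(x-x_0-c_i\tau)^{m-j}$, so its reduction modulo
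$\tau$ is divisible by $(x-x_0)^{n(m-j)}$. The reduction $\bar f$ of $f$ thus has
$v_{\Gamma,n}(\bar f)\ge nm$.

With $\lambda=\sqrt{n/l}$ and $t=\lambda^2l=n$, we have shown that $W_l(lk)$
reaches $nm>\lambda lk$. This contradicts the admissibility of $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{refined}(a)]
Combine Corollary~\ref{basic} with Proposition~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}(a)]
Let $R$ be a ruling of the scroll. Then $h^0(L+iR)=l+2i+2=n+1$, so any $n$ points
lie on a member of $|L+iR|$. Such a curve has degree $l+i$, so
$\epsilon(L,n)\le(l+i)/n$. Since $(l+i)^2-nl=i^2-l<0$, this number is less than
$\sqrt{l/n}$. Taking $d=1$ and $r=l+i$ in the definition of $\varepsilon_{n,l}$
and using \cite[Theorem I.1]{H}, we also get
$\epsilon(L,n)\ge\varepsilon_{n,l}\ge(l+i)/n$.
\end{proof}

\section{Refinement to All Degrees}\label{sec:sum}

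If $l$ is prime, Corollary~\ref{basic} gives nothing better than $n\ge4l$. To go
further, we break the cone of degree $l_1+l_2$ into cones of degrees $l_1$ and
$l_2$ meeting along a ruling. Degenerations to reducible surfaces have often been
used to bound Seshadri constants, with each point assigned to one component; see
for instance \cite{Bi,I2}. That will not do here, because the numbers
$\lambda^2l_1$ and $\lambda^2l_2$ of points which the components should receive
need not be integers. Instead we let a single germ approach the double curve,
at a rate which divides the weight $t$ between the components in the required
real proportion.

\begin{lemma}\label{sum}
If $\lambda$ is admissible for $l_1$ and for $l_2$, then it is admissible for
$l_1+l_2$.
\end{lemma}

\begin{proof}
Put $l=l_1+l_2$, $t_1=\lambda^2l_1$, $t_2=\lambda^2l_2$ and $t=t_1+t_2$.

Let $K$ be the field of the generic germ. By hypothesis, for $\nu=1,2$ and all
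$d\ge0$, every nonzero $g\in W_{l_\nu}(d)\otimes K$ has value at most $\lambda d$
at the generic germ with weight $t_\nu$. Translations in $x$ and $y$ preserve the
spaces $W_{l_\nu}(d)\otimes K$, so we may move the center of this germ to the
origin. The terms of its series of degree greater than $t$ do not affect the
values. Thus there is a polynomial $\gamma\in K[x]$ with $\gamma(0)=0$ and the
following property:
\begin{equation}\label{hyp}
\begin{gathered}
\text{every nonzero $g\in W_{l_\nu}(d)\otimes K$, expanded in $x$ and
$y-\gamma(x)$,}\\
\text{contains a monomial $x^i(y-\gamma(x))^j$ with $i+t_\nu j\le\lambda d$.}
\end{gathered}
\end{equation}

Let $K'$ be the field of Hahn series in $\tau$ with real exponents and
coefficients in $K$. It has a valuation with $\val(\tau^a)=a$, valuation ring
$\mathcal O$ and residue field $K$. By the \emph{reduction} of a nonzero Laurent
polynomial over $K'$ we mean its image over $K$ after it has been multiplied by a
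power of $\tau$ so that the least valuation of a coefficient is $0$. Put
$\rho=t_2/t$, and let $\Gamma$ be the germ over $K'$ at $x_0=\tau^\rho$ of the
curve
\[
y=x^{l_2}\bigl(\gamma(x)+\gamma(\tau/x)\bigr).
\]
It suffices to prove that $v_{\Gamma,t}(f)\le\lambda d$ for every nonzero
$f\in W_l(d)\otimes K'$.

\emph{The two components.} Put $z=x^{-l_2}y$ and $x'=\tau/x$. The monomials
$x^iz^\beta$ of $f$ satisfy
\[
i+l_1\beta\le d\qquad\text{and}\qquad-i+l_2\beta\le0 .
\]
Let $f_1(x,z)$ be the reduction of $f$ in the variables $x,z$, and let
$f_2(x',z)$ be its reduction in the variables $x',z$. Let $e_1$ be the least
exponent of $x$ in $f_1$, and let $e_2$ be the least exponent of $x'$ in $f_2$.
After renaming the variables,
\[
x^{-e_1}f_1\in W_{l_1}(d-e_1)\otimes K,\qquad
(x')^{-e_2}f_2\in W_{l_2}(-e_2)\otimes K .
\]
Let $m_i$ be the least valuation of a coefficient of a monomial $x^iz^\beta$ in
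$f$, as $\beta$ varies. Then $i=e_1$ minimizes $m_i$, and $i=-e_2$ minimizes
$m_i+i$. So $m_{e_1}-e_2\le m_{-e_2}-e_2\le m_{e_1}+e_1$, and hence
$e_1+e_2\ge0$.

Let $v_1$ be the least value of $i+t_1j$ over the monomials
$x^i(z-\gamma(x))^j$ of $f_1$. Let $v_2$ be the least value of $i+t_2j$ over the
monomials $(x')^i(z-\gamma(x'))^j$ of $f_2$. By \eqref{hyp} we have
$v_1\le e_1+\lambda(d-e_1)$ and $v_2\le e_2-\lambda e_2$. Therefore
\begin{equation}\label{total}
v_1+v_2\le\lambda d-(\lambda-1)(e_1+e_2)\le\lambda d .
\end{equation}

\emph{The germ.} Put $u=z-\gamma(x)-\gamma(x')$ and write
\[
f=\sum_jg_j(x)u^j=\sum_{i,j}c_{ij}x^iu^j,\qquad\omega_{ij}=\val(c_{ij}).
\]
As $x^{l_2}$ is a unit at $x_0$, we have
$v_{\Gamma,t}(f)=\min_j(\ord_{x_0}g_j+tj)$.

The substitution $z\mapsto u$ is an automorphism of $\mathcal O[x^{\pm1},z]$
which reduces to $z\mapsto z-\gamma(x)$. It is also an automorphism of
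$\mathcal O[(x')^{\pm1},z]$ which reduces to $z\mapsto z-\gamma(x')$.
Consequently $v_1$ is the least value of $i+t_1j$ among the pairs minimizing
$\omega_{ij}$, and $v_2$ is the least value of $-i+t_2j$ among the pairs
minimizing $\omega_{ij}+i$.

Our choice of $\rho$ gives $\rho t_1=(1-\rho)t_2$, so we may define
\[
\Omega_{ij}=\omega_{ij}+\rho(i+t_1j)=(\omega_{ij}+i)+(1-\rho)(-i+t_2j).
\]
Since $0<\rho<1$, the two expressions show that every pair $(i,j)$ minimizing
$\Omega_{ij}$ satisfies both
\[
i+t_1j\le v_1\qquad\text{and}\qquad-i+t_2j\le v_2 .
\]
Fix a value of $j$ which occurs in such a pair. Let $i_-$ and $i_+$ be the least
and the greatest $i$ for which $(i,j)$ minimizes $\Omega$. The reduction of the
Laurent polynomial $g_j(\tau^\rho\zeta)$ in $\zeta$ has its exponents in
$[i_-,i_+]$, so it vanishes at $\zeta=1$ to order at most $i_+-i_-$. Reduction
cannot decrease the order of vanishing at $\zeta=1$. Hence
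$\ord_{x_0}g_j\le i_+-i_-$, and by \eqref{total}
\[
v_{\Gamma,t}(f)\le(i_++t_1j)+(-i_-+t_2j)\le v_1+v_2\le\lambda d .\qedhere
\]
\end{proof}

For a positive integer $r$, let $S_r$ be the set of those $l$ for which every
$\lambda\ge1+2/r$ is admissible. Clearly $S_{r+1}\subset S_r$. By
Lemma~\ref{sum}, $S_r$ is closed under addition. By Corollary~\ref{basic}, it
contains every $l\ge r^2$ with $r\mid2l$. We will also use the elementary fact
that every integer $\ge a(a-1)$ is a nonnegative integer combination of $a$ and
$a+1$.

\begin{proof}[Proof of Theorem~\ref{main}]
If $L$ is very ample, then $|L|$ contains an integral curve by Bertini's theorem.
The hypothesis on $n$ says that $\sqrt{n/l}\ge1+5/\sqrt l$. By
Proposition~\ref{transfer}, it is therefore enough to find $r$ with $l\in S_r$
and $l\le25r^2/4$.

The set $S_r$ contains $ri$ for all $i\ge r$, and $(r+1)j$ for all $j\ge r+1$. So
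it contains every integer which is at least
\[
r^2+(r+1)^2+r(r-1)=3r^2+r+1 .
\]
If $l\ge31$, let $r$ be the largest integer with $3r^2+r+1\le l$. Then $r\ge3$,
$l\in S_r$ and $l\le3r^2+7r+4\le25r^2/4$.

For $l\le3$ take $r=1$, and for $4\le l\le25$ take $r=2$. For $26\le l\le30$ take
$r=3$: we have $9,27\in S_3$ and $20,26,28,30\in S_4\subset S_3$, and
$29=9+20$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{refined}(b)]
Corollary~\ref{basic}, with $r=2a$ and with $r=2a+2$, shows that $S_{2a}$
contains $ai$ for all $i\ge4a$, and $(a+1)j$ for all $j\ge4(a+1)$. So it contains
every integer which is at least $4a^2+4(a+1)^2+a(a-1)=9a^2+7a+4$. Now apply
Proposition~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}(b)]
Part (a) with $i=\lceil\sqrt l\,\rceil-1$ gives
$n_0(l)\ge l+2\lceil\sqrt l\,\rceil$. Theorem~\ref{main} gives
$n_0(l)<(\sqrt l+5)^2+1$. Finally, the largest $a$ allowed in
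Proposition~\ref{refined}(b) is $\sqrt l/3+O(1)$, and for this $a$ we have
$(1+1/a)^2l=l+6\sqrt l+O(1)$.
\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{corA}]
Apply Theorem~\ref{main} to $L=\nu H$, and use
$\epsilon(\nu H,n)=\nu\,\epsilon(H,n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
The proof of Theorem~\ref{main} shows that Proposition~\ref{transfer} applies. An
ample divisor has positive square, so the condition $d^2l>m^2n$ is necessary for
ampleness. It is sufficient by Proposition~\ref{transfer} with $c=m/d$.

If $d^2l<m^2n$, choose a rational $c$ with $dl/(mn)<c<\sqrt{l/n}$. For general
points $L'-cE$ is ample, and its intersection with $dL'-mE$ is $dl-cmn<0$. So
$|dL'-mE|$ is empty.
\end{proof}

\begin{remark}
The open set of $n$-tuples in Corollary~\ref{corB} may depend on $d/m$. The
corollary holds over every algebraically closed field, countable or not. If $\kk$
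is uncountable, we can intersect these open sets over all $d$ and $m$. It follows
that, for $n\ge(\sqrt l+5)^2$ very general points $p_1,\dots,p_n$, every curve $C$
on $X$ satisfies the Nagata type inequality
\[
L\cdot C\ \ge\ \sqrt{l/n}\,\sum_{i=1}^n\operatorname{mult}_{p_i}C .
\]
\end{remark}

\end{document}
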